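\documentclass[11pt]{amsart}
\usepackage{latexsym,amsmath,amssymb,amsfonts}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RHom}{\mathbb{R}\mathrm{Hom}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Null-homologous tori and point objects]{\textbf{Null-homologous Lagrangian tori and point objects in Calabi--Yau manifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the question whether a Lagrangian torus with vanishing Maslov class in a closed Calabi--Yau manifold must have a non-zero homology class. This is known for K3 surfaces and for tori. We show that it fails, in every complex dimension $n\geq 4$, for a simply connected projective Calabi--Yau manifold with a K\"ahler form. It also fails for a simply connected symplectic six-manifold with $c_1=0$. We prove the mirror statement as well: for every $n\geq 4$, the derived category of a Calabi--Yau $n$-fold can contain a point object whose class in topological K-theory is zero.
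\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Every Darboux chart contains Lagrangian tori, and these are null-homologous. In a Calabi--Yau manifold, the tori which matter for mirror symmetry are those whose Maslov class vanishes, as they are expected to correspond to the points of a mirror variety (see \cite{syz}). A special Lagrangian torus has a non-zero homology class, because it is calibrated, and a point of a smooth projective variety has a non-zero class in K-theory. This suggests the following question, usually attributed to Seidel (see the introductions of \cite{shsm,enve}): \emph{is the homology class of a Maslov zero Lagrangian torus in a closed Calabi--Yau manifold always non-zero, and even primitive?} Its categorical form asks the same of a \emph{point object}, that is, of an object whose derived endomorphisms are those of a skyscraper sheaf.

The answers known to us are all positive. Abouzaid and Smith \cite{absm} treated the standard symplectic torus, and Sheridan and Smith \cite{shsm} certain K3 surfaces. In both cases homological mirror symmetry reduces the question to its categorical form. Entov and Verbitsky \cite{enve} then extended these results to all K\"ahler forms on tori and on K3 surfaces.

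Our main result is Theorem \ref{t1}, which gives a negative answer. For every $n\geq 4$ we construct a simply connected projective Calabi--Yau $n$-fold $X$, a K\"ahler form on $X$, and an embedded Lagrangian torus $L$ with vanishing Maslov class such that
$$[L]=0 \quad \textrm{in } H_n(X,\ZZ).$$
In fact all the integer multiples of one non-torsion class are represented by such tori, so their divisibility is not bounded either. Theorem \ref{t2} gives a null-homologous Maslov zero torus in a closed simply connected symplectic six-manifold with $c_1=0$. Theorem \ref{t3} answers the categorical question negatively for $n\geq 4$.

The proof of Theorem \ref{t1} rests on three facts.

\begin{enumerate}
\item The Kummer construction of Borcea and Voisin \cite{bo,vo} takes a Calabi--Yau manifold $Z$ with an involution $g$ to a Calabi--Yau manifold $X$ containing the product of $Z$ with an annulus. The product of a class $a+g_*a$ with the core circle of the annulus is zero in $X$.

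\item The K\"ahler form of $X$ can be chosen to be a product on this region. Any symplectomorphism of $Z$ then acts on the region, whether or not it extends to $X$.

\item For a suitable threefold $Z$, symplectomorphisms act transitively on the primitive vectors of $H_3(Z,\ZZ)$. This follows from the monodromy computations of Beauville \cite{be} and Janssen \cite{ja}.
\end{enumerate}

We start with an essential torus in $Z$, use $(3)$ to move its class to one of the form $a+g_*a$, and multiply by the circle. Higher dimensions are reached by iterating the Kummer construction, as in \cite{cyhu}. For point objects, $(3)$ is replaced by an explicit product of four spherical twists. No form of mirror symmetry is used in the proofs.

One case is not settled here, namely that of K\"ahler manifolds of complex dimension three. The Hodge index theorem prevents our construction from starting with a K3 surface (see \S 6), and we do not claim that the six-manifold of Theorem \ref{t2} is K\"ahler. We also do not study the Floer theory of our tori. \\

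\textbf{Conventions:} A \emph{Calabi--Yau $n$-fold}, for $n\geq 2$, is a simply connected smooth complex projective variety of dimension $n$, with trivial canonical bundle and with $h^{p,0}=0$ for $0<p<n$. Homology has integer coefficients. Lagrangian submanifolds are closed, embedded and oriented.

Let $M$ be a simply connected symplectic manifold with $c_1=0$. Choose a compatible almost complex structure and a nowhere vanishing form $\Omega$ of type $(n,0)$. The \emph{Maslov class} of a Lagrangian $L$ vanishes when the function $\Omega|_L/\mathrm{vol}_L : L \to \CC^*$ is null-homotopic. This condition is independent of the choices, and is therefore preserved by symplectomorphisms (see \cite{se}).

\section{Calabi--Yau manifolds with a reflection}

\begin{df}\label{d1}
A \emph{reflection} of a Calabi--Yau manifold $Z$ is a holomorphic involution $g$ whose fixed locus $Z^g$ is a non-empty smooth divisor.
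\end{df}

Looking at a fixed point, we see that a reflection multiplies the holomorphic volume form $\Omega_Z$ by $-1$.

Let $E=\CC/(\ZZ+i\ZZ)$, with coordinate $z$, and put $E^\circ=E\setminus E[2]$. Given $(Z,g)$, with $Z$ of dimension $n$, the involution $\iota=(g,-1)$ of $Z\times E$ has the smooth fixed locus $\Sigma=Z^g\times E[2]$, of codimension two. We denote by
$$\sigma : Y \longrightarrow Z\times E, \qquad p : Y \longrightarrow X=Y/\iota$$
the blow-up of $\Sigma$ and the quotient by the lifted involution. The involution $(g,1)$ induces an involution $g'$ of $X$. We call $(X,g')$ the \emph{Kummer manifold} of $(Z,g)$. The following proposition is well known (see \cite{bo,vo,cyhu}).

\begin{prop}\label{p1}
The variety $X$ is a Calabi--Yau $(n+1)$-fold, and $g'$ is a reflection.
\end{prop}

\textit{Proof:} Near a point of $\Sigma$ there are coordinates $(x,y,w)$, with $w\in\CC^{n-1}$, in which $\iota=(-x,-y,w)$ and $(g,1)=(-x,y,w)$. The corresponding part of $X$ is covered by the charts $(x^2,y/x,w)$ and $(y^2,x/y,w)$. Thus $X$ is smooth, and the invariant form $\Omega_Z\wedge dz$ descends to a nowhere vanishing form $\Omega_X$. In both charts $g'$ changes the sign of the second coordinate only. Away from the exceptional divisor, its fixed locus is the image of $(Z^g\times E)\cup(Z\times E[2])$. Hence $g'$ is a reflection.

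The variety $X$ is projective, as a finite quotient of $Y$. Its holomorphic forms pull back to $\iota$-invariant forms on $Z\times E$, and these exist only in degrees $0$ and $n+1$. Finally, $X$ is the quotient of a blow-up of $Z\times\CC$, which is simply connected, by the group $\ZZ^2\rtimes\{\pm1\}$. This group acts properly and is generated by elements having a fixed point, so $X$ is simply connected by Armstrong's theorem \cite{ar}. \hfill $\Box$ \\

The Kummer manifold comes with a fibration $f : X\to E/\{\pm1\}\simeq\PP^1$, satisfying $f\circ g'=f$, and with an \'etale morphism
$$j : Z\times E^\circ \longrightarrow X.$$
For $e\in E^\circ$, the map $j_e=j(-,e)$ identifies $Z$ with a fibre of $f$, and
\begin{equation}\label{e1}
j_{-e}=j_e\circ g.
\end{equation}

\section{Tubes}

We keep the notation of the previous section. Consider the circle and the two open annuli
$$\gamma=\{\mathrm{Im}\, z=\tfrac14\}\ \subset\ A=\{\tfrac18<\mathrm{Im}\, z<\tfrac38\}\ \subset\ B=\{0<\mathrm{Im}\, z<\tfrac12\}$$
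in $E$. As $B$ and $-B$ are disjoint, $j$ identifies $Z\times B$ with an open subset of $X$. We shall also use the annuli
$$W_+=\{|\mathrm{Im}\, z|<\tfrac38\}, \qquad W_-=\{|\mathrm{Im}\, z-\tfrac12|<\tfrac38\},$$
which are stable under $-1$. The open sets $X_\pm=p(\sigma^{-1}(Z\times W_\pm))$ cover $X$, and their intersection is $Z\times A$.

\begin{df}\label{d2}
The \emph{tube} over a class $a\in H_n(Z)$ is the class
$$\tau(a)=j_*(a\times[\gamma])\in H_{n+1}(X).$$
\end{df}

\begin{lem}\label{l1}
Let $a\in H_n(Z)$.
\begin{enumerate}
\item The class $(a+g_*a)\times[\gamma]$ has zero image in $H_{n+1}(X_+)$ and in $H_{n+1}(X_-)$. In particular $\tau(a+g_*a)=0$.
\item We have $g'_*\tau(a)=-\tau(a)$.
\item If $a-g_*a$ is not torsion, then $\tau(a)$ is not torsion.
\end{enumerate}
\end{lem}

\textit{Proof:} $(1)$ Let $W=W_\pm$. The map $\sigma$ is proper, so Poincar\'e duality and the pull-back of compactly supported cohomology define a homomorphism
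$$\sigma^! : H_{n+1}(Z\times W)\longrightarrow H_{n+1}(\sigma^{-1}(Z\times W)).$$
It commutes with $\iota_*$, and it sends the class of a cycle disjoint from $\Sigma$ to the class of its inverse image. Hence $\Theta=p_*\sigma^!$ satisfies $\Theta\circ\iota_*=\Theta$, and it sends $b\times[\gamma]$ to $j_*(b\times[\gamma])\in H_{n+1}(X_\pm)$ for every $b$. Multiplication by $-1$ acts by $-1$ on $H_1(W)$, so
$$\iota_*(a\times[\gamma])=-g_*a\times[\gamma].$$
Applying $\Theta$ gives the assertion.

$(2)$ On $Z\times B$ the involution $g'$ is $(g,1)$. Thus $g'_*\tau(a)=\tau(g_*a)$, which is $-\tau(a)$ by $(1)$.

$(3)$ We now use $\sigma^!$ over the whole of $E$, together with the transfer $p^!$. With rational coefficients we have $p^!p_*=1+\iota_*$ and $\sigma_*\sigma^!=1$. Therefore $\sigma_*p^!\tau(a)=(a-g_*a)\times[\gamma]$, which is non-zero by the K\"unneth formula. \hfill $\Box$ \\

In order for tubes over Lagrangians to be Lagrangian, we need a K\"ahler form adapted to the region $Z\times A$.

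\begin{lem}\label{l2}
Let $\omega$ be a $g$-invariant K\"ahler form on $Z$ with rational cohomology class. There is a $g'$-invariant K\"ahler form $\omega'$ on $X$, with rational class, whose restriction to $Z\times A$ is the sum of $\omega$ and of an area form on $A$.
\end{lem}

\textit{Proof:} A positive multiple of $[\omega]$ is the class of an ample line bundle $H$. Let $H'$ be ample on $E$, and let $D\subset Y$ be the exceptional divisor. For $k$ large, $\sigma^*(H\boxtimes H')^{k}(-D)$ is ample on $Y$. Its norm is ample on $X$, and restricts to the class $2k\,c_1(H)$ on each $j_e(Z)$. After rescaling and averaging, we obtain a $g'$-invariant K\"ahler form $\eta$ on $X$, with rational class, such that $j_e^*[\eta]=[\omega]$.

Since $H^1(Z,\mathbb{R})=0$, the real $(1,1)$-form $\eta-\omega$ is exact on $Z\times B$. Since $H^1(Z,\OO_Z)=0$ and $B$ is Stein, we have $H^1(Z\times B,\OO)=0$. It follows that
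$$\eta=\omega+i\partial\bar\partial\psi \quad \textrm{on } Z\times B$$
for a smooth real function $\psi$, which we may take to be $g$-invariant. Let $\rho : B\to[0,1]$ be smooth, compactly supported, and equal to $1$ on $A$. The form $\eta_1=\eta-i\partial\bar\partial(\rho\psi)$ is defined on all of $X$, and it equals $\eta$ outside the compact set $Z\times\mathrm{supp}\,\rho$. On the fibre over $z\in B$ it restricts to $\rho(z)\omega+(1-\rho(z))\eta$, which is positive. As $f$ is a submersion on $Z\times B$, the form
$$\omega'=\eta_1+Nf^*\omega_{FS}$$
is K\"ahler for every large integer $N$. It is $g'$-invariant, and on $Z\times A$ it equals $\omega+Nf^*\omega_{FS}$. \hfill $\Box$ \\

\begin{prop}\label{p2}
Let $\omega$ and $\omega'$ be as in Lemma \ref{l2}, and let $L\subset(Z,\omega)$ be a Maslov zero Lagrangian torus. Then $L\times\gamma\subset(X,\omega')$ is a Maslov zero Lagrangian torus, and its class is $\tau([L])$.
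\end{prop}

\textit{Proof:} The torus $L\times\gamma$ is embedded in $Z\times A$, and it is Lagrangian because $\omega'$ is a product there. On this open set $\Omega_X=\Omega_Z\wedge dz$, and $dz$ is real along $\gamma$. The argument of $\Omega_X$ on $L\times\gamma$ is thus the pull-back of the argument of $\Omega_Z$ on $L$. \hfill $\Box$

\section{Tori near a normal crossing}

We shall start from two families of Calabi--Yau manifolds. For $d=2$ we take the smooth quartic surfaces in $\PP^3$, and for $d=3$ the smooth complete intersections of a quadric and a quartic in $\PP^5$. We call them \emph{quartics of dimension $d$}, and we give them the restriction of the Fubini--Study form.

Each family has a connected parameter space. By Moser's theorem, a path in this space gives a symplectomorphism between the quartics at its two ends, which induces parallel transport on homology. In particular every monodromy transformation is induced by a symplectomorphism. Moser's theorem also shows that any two K\"ahler forms in the hyperplane class are symplectomorphic.

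The next lemma is the usual construction of the vanishing torus of a maximal degeneration.

\begin{lem}\label{l3}
Every quartic of dimension $d$ contains a Maslov zero Lagrangian torus whose homology class is non-zero.
\end{lem}

\textit{Proof:} It is enough to treat one quartic, with one K\"ahler form in the hyperplane class. Let $Q$ be $\PP^3$ if $d=2$, and a smooth quadric in $\PP^5$ if $d=3$. Consider the pencil of anticanonical divisors
$$Z_t=\{l_1l_2l_3l_4=tF\}\subset Q,$$
where the linear forms $l_i$ and the quartic form $F$ are general. Then $Z_t$ is smooth for small $t\neq0$. Choose a point $o\in Q$ at which $d+1$ of the $l_i$ vanish. As $F(o)\neq0$, there are holomorphic coordinates $y_0,\dots,y_d$ centred at $o$ in which $Z_t$ has the equation $y_0\cdots y_d=t$.

Near $o$, the Fubini--Study form has a potential $\varphi$ with $\varphi(0)=0$ and $\varphi\geq C|y|^2$ for some $C>0$. On a small ball, replace $\varphi$ by the regularized maximum of $\varphi$ and $\varepsilon|y|^2+\varepsilon^2$ (see \cite[Ch. I, Lemma 5.18]{de}). For small $\varepsilon$, the first function is the larger near the boundary of the ball, and the second is the larger near $o$. We thus obtain a K\"ahler form on $Q$, in the hyperplane class, which near $o$ is a constant multiple of $i\sum dy_k\wedge d\bar y_k$. For this form and for small $t$, the torus
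$$L=\{\,y\in Z_t \ :\ |y_0|=\dots=|y_d|\,\}$$
is Lagrangian in $Z_t$.

By the residue formula, a holomorphic volume form of $Z_t$ is given near $o$ by
$$\Omega=u\cdot\frac{dy_1}{y_1}\wedge\dots\wedge\frac{dy_d}{y_d},$$
where $u$ is holomorphic, independent of $t$, and non-zero at $o$. The argument of $\Omega|_L$ is therefore almost constant when $t$ is small. This shows that the Maslov class of $L$ vanishes, and also that $\int_L\Omega\neq0$. \hfill $\Box$

\section{Monodromy and invariant classes}

Let $g$ be the involution $x_0\mapsto-x_0$ of projective space. It preserves the Fubini--Study form. We say that a quartic is \emph{symmetric} if it has equations
$$\begin{array}{ll}
x_0^4+x_0^2\,q(x_1,x_2,x_3)+F(x_1,x_2,x_3)=0 & \textrm{for } d=2,\\[2pt]
x_0^2=q(x_1,\dots,x_5),\quad F(x_1,\dots,x_5)=0 & \textrm{for } d=3,
\end{array}$$
with $q$ of degree two and $F$ of degree four. These equations define a smooth variety for general $q$ and $F$. This variety does not contain the point $[1:0:\dots:0]$, so $g$ induces a reflection on it.

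\begin{lem}\label{l4}
For $d=2$ and $d=3$ there is a symmetric quartic $Z$ with classes $\delta,\delta'\in H_d(Z)$ such that
$$\delta\cdot\delta'=1, \qquad g_*a\cdot b=0 \quad \textrm{for all } a,b\in\{\delta,\delta'\}.$$
When $d=2$, these classes have square $-2$ and are orthogonal to the hyperplane class.
\end{lem}

\textit{Proof:} For $d=2$ we start from the equation $(x_0^2-x_1^2)^2+x_1^2x_2^2+x_1x_3^3=0$. For $d=3$ we start from $q=x_1^2$ and $F=x_1^2(x_2^2+x_3^2+x_4^2)+x_1x_5^3$. In both cases the variety has singularities of type $A_2$ at the two points $[\pm1:1:0:\dots:0]$, which are exchanged by $g$. Let $Z$ be given by a small general perturbation of $q$ and $F$. It contains two disjoint Milnor fibres, exchanged by $g$ and lying in the chart $x_1\neq0$. We take for $\delta$ and $\delta'$ the two standard vanishing cycles of one of them, suitably oriented. \hfill $\Box$ \\

We need the following two results on monodromy groups (see \cite[Th\'eor\`emes 2 and 6]{be}, the second of which relies on \cite{ja}).

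\begin{itemize}
\item For $d=2$, the monodromy group consists of the isometries of $H_2(Z)$ which fix the hyperplane class $h$ and preserve the orientation of the positive definite planes in $h^\perp\otimes\mathbb{R}$.

\item For $d=3$, the monodromy group is either the whole symplectic group of $H_3(Z)$, or the stabilizer of a quadratic refinement $\kappa : H_3(Z)\to\ZZ/2$ of the intersection form which takes the value $1$ on every vanishing cycle.
\end{itemize}

\begin{prop}\label{p3}
Let $Z$ be a quartic of dimension three. The symplectomorphisms of $Z$ act transitively on the primitive vectors of $H_3(Z)$.
\end{prop}

\textit{Proof:} The symplectic group of a unimodular lattice is transitive on primitive vectors, so it suffices to exclude the existence of $\kappa$. Consider a general complete intersection containing the plane $\Pi=\{x_0=x_1=x_2=0\}$,
$$Z_0=\Big\{\sum_{i=0}^2x_il_i=\sum_{i=0}^2x_ic_i=0\Big\},$$
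with the $l_i$ linear and the $c_i$ cubic. It is smooth away from $\Pi$ by Bertini's theorem. On $\Pi$ it is singular exactly where $(c_0,c_1,c_2)$ is a multiple of $(l_0,l_1,l_2)$. By the Euler sequence this is the zero scheme of a general section of $T_\Pi(2)$, which consists of $c_2(T_\Pi(2))=13$ reduced points. At each of them the quadric has local coordinates $u_1,u_2,v_1,v_2$ in which $Z_0=\{u_1v_1+u_2v_2=0\}$ and $\Pi=\{u_1=u_2=0\}$.

A smoothing of $Z_0$ therefore contains thirteen disjoint vanishing spheres $\delta_1,\dots,\delta_{13}$. The plane $\Pi$, with a small ball removed around each node, gives a relation $\sum\pm\delta_i=0$ in homology. As the $\delta_i$ are pairwise orthogonal, applying $\kappa$ would give $13=0$ in $\ZZ/2$. \hfill $\Box$ \\

In dimension two we shall use a weaker property.

\begin{prop}\label{p4}
Let $Z$ be the surface of Lemma \ref{l4}, and put $r=\delta+g_*\delta$. For every $l\in h^\perp$ with $l^2=0$ there are symplectomorphisms $\phi_1$ and $\phi_2$ of $Z$ such that $l=\phi_{2*}r-\phi_{1*}r$.
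\end{prop}

\textit{Proof:} We may assume that $l\neq 0$. The lattice $\Lambda=h^\perp$ is isomorphic to $U^2\oplus E_8(-1)^2\oplus\langle-4\rangle$, where $U$ is the hyperbolic plane. Say that $v\in\Lambda$ has divisibility one if $v\cdot\Lambda=\ZZ$. By Eichler's criterion (see \cite[Prop. 3.3]{ghs}), two vectors of divisibility one with the same square are related by a product of Eichler transvections. These transvections are unipotent and act trivially on $\Lambda^*/\Lambda$, so they extend to elements of the monodromy group.

The discriminant form of $\Lambda$ is $k\mapsto-k^2/4$ modulo $2$, on $\ZZ/4$, and it has no non-zero isotropic element. The primitive vector proportional to $l$ thus has divisibility one, and is equivalent to a basis vector of $U$. In particular, the orthogonal of $l$ in $\Lambda$ contains a copy of $E_8(-1)$. Choose in this copy a vector $r_1$ of square $-4$. It is primitive, so the same copy contains a vector $v$ with $r_1\cdot v=1$. Then $r_1$ and $r_2=r_1+l$ both have square $-4$ and divisibility one. The same is true of $r$, since $r\cdot\delta'=1$. Hence $r_1$ and $r_2$ are in the monodromy orbit of $r$. \hfill $\Box$

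\section{Null-homologous Lagrangian tori}

We can now prove the main theorem.

\begin{thm}\label{t1}
For every $n\geq4$ there are a Calabi--Yau $n$-fold $X$, a K\"ahler form on $X$ with rational class, and a non-torsion class $c\in H_n(X)$, such that for every $m\in\ZZ$ the class $mc$ is represented by a Maslov zero Lagrangian torus.

In particular, $X$ contains a Maslov zero Lagrangian torus which is null-homologous over $\ZZ$.
\end{thm}

\textit{Proof:} We begin with $n=4$. Let $Z$, $\delta$ and $\delta'$ be given by Lemma \ref{l4} for $d=3$. By Lemma \ref{l3}, $Z$ contains a Maslov zero Lagrangian torus $L$ whose class is $k$ times a primitive vector, for some $k\geq1$. For $m\in\ZZ$, put
$$a_m=\delta+g_*\delta+m\delta'.$$
The intersection form on $H_3(Z)$ is alternating, so $a_m\cdot\delta'=1$, and $a_m$ is primitive. By Proposition \ref{p3} there is a symplectomorphism $\phi_m$ of $Z$ such that $[\phi_m(L)]=ka_m$. The torus $\phi_m(L)$ again has vanishing Maslov class.

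Let $(X,g')$ be the Kummer manifold of $(Z,g)$, with the K\"ahler form of Lemma \ref{l2}. This form does not depend on $m$. By Proposition \ref{p2} and Lemma \ref{l1} $(1)$, $\phi_m(L)\times\gamma$ is a Maslov zero Lagrangian torus in $X$, of class
$$k\,\tau(\delta+g_*\delta)+km\,\tau(\delta')=mc, \qquad \textrm{where } c=k\,\tau(\delta').$$
We have $\delta\cdot(\delta'-g_*\delta')=1$, so $c$ is not torsion by Lemma \ref{l1} $(3)$. Moreover $g'_*c=-c$ by Lemma \ref{l1} $(2)$.

We continue by induction. Suppose that the statement holds for $(X,c)$ in dimension $n$, and that $X$ has a reflection which preserves the K\"ahler form and sends $c$ to $-c$. Form the Kummer manifold of $X$ with respect to this reflection, with the K\"ahler form of Lemma \ref{l2}. By Proposition \ref{p2}, each class $m\,\tau(c)$ is represented by a Maslov zero Lagrangian torus. By Lemma \ref{l1}, the class $\tau(c)$ is not torsion, and the new reflection sends it to its opposite. This is the induction hypothesis in dimension $n+1$. \hfill $\Box$ \\

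The torus obtained for $m=0$ is not the image of a special Lagrangian submanifold under any diffeomorphism. The tori obtained for different values of $|m|$ are pairwise inequivalent under diffeomorphisms of $X$, since their classes have different divisibilities modulo torsion.

\section{Symplectic six-manifolds}

The argument above cannot be started one dimension lower. If $g$ is a reflection of a K3 surface, the invariant classes are of type $(1,1)$. By the Hodge index theorem, none of them is non-zero, isotropic and orthogonal to a K\"ahler class. We get around this by regluing the two halves of the Kummer manifold, in the manner of Gompf \cite{go}, at the price of losing the complex structure.

\begin{thm}\label{t2}
There is a closed simply connected symplectic manifold $M$ of real dimension six, with $c_1(M)=0$, containing a Maslov zero Lagrangian torus which is null-homologous over $\ZZ$.
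\end{thm}

\textit{Proof:} Let $Z$ be the surface of Lemma \ref{l4}, put $r=\delta+g_*\delta$, and let $L\subset Z$ be a Maslov zero Lagrangian torus. Its class is isotropic and orthogonal to $h$. By Proposition \ref{p4}, after replacing $L$ by $\phi_1^{-1}(L)$, we may assume that
$$[L]=\phi_*r-r$$
for a symplectomorphism $\phi$ of $Z$.

Let $X=X_+\cup X_-$ be the Kummer manifold of $(Z,g)$, with the form $\omega'$ of Lemma \ref{l2}. We define $M$ by gluing $X_-$ to $X_+$ along $Z\times A$ in a new way, identifying $(x,z)\in X_-$ with $(\phi(x),z)\in X_+$. Equivalently, we cut $X$ along the hypersurface $Z\times\gamma$ and reglue by $\phi\times\mathrm{id}$. The result is a closed manifold, and it is symplectic because $\omega'$ is a product on $Z\times A$.

Each $X_\pm$ is the quotient of a blow-up of the product of $Z$ with a strip by an infinite dihedral group, generated by two involutions with fixed points. It is therefore simply connected, as in Proposition \ref{p1}. By van Kampen's theorem, so is $M$.

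On each half we have a compatible complex structure and a volume form of type $(3,0)$. On the overlap these two sets of data have the same factor on $A$, and their factors on $Z$ are $(J_Z,\Omega_Z)$ and $\phi^*(J_Z,\Omega_Z)$. The latter are homotopic, because the space of compatible almost complex structures is contractible and $H^1(Z,\ZZ)=0$. We use such a homotopy to interpolate over a sub-annulus of $A$ disjoint from $\gamma$. This gives a compatible almost complex structure on $M$ with a nowhere vanishing $(3,0)$-form, both equal to those of $X_+$ near $Z\times\gamma$. Thus $c_1(M)=0$, and the torus $L\times\gamma\subset X_+$ is Lagrangian with vanishing Maslov class in $M$.

In the coordinates of $X_+$, the class of this torus is $\phi_*r\times[\gamma]-r\times[\gamma]$. The second term vanishes in $H_3(X_+)$ by Lemma \ref{l1} $(1)$. In the coordinates of $X_-$ the first term is $r\times[\gamma]$, and it vanishes in $H_3(X_-)$ by the same lemma. \hfill $\Box$

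\section{Point objects with trivial class}

We end with the categorical form of the question. Point objects were introduced in \cite{boor}. We use the more restrictive notion of \cite[D\'ef. 5.1]{tova}, in which the condition on the Serre functor is automatic for a Calabi--Yau manifold.

\begin{df}\label{d3}
Let $X$ be a Calabi--Yau $n$-fold. An object $P\in D^b(X)$ is a \emph{point object} if the dg-algebra $\RHom(P,P)$ is quasi-isomorphic to the exterior algebra on $n$ generators of degree one, with zero differential.
\end{df}

We write $K(X)$ for the Grothendieck group of $X$ modulo algebraic equivalence. It maps to topological K-theory, and the Euler form $\chi$ is defined on it. On a Calabi--Yau threefold, $\chi$ is alternating. By \cite{seth}, a spherical object $S$ on such a threefold gives a Fourier--Mukai autoequivalence $T_S$, and
\begin{equation}\label{e2}
[T_S^{\pm1}(F)]=[F]\mp\chi(S,F)\,[S].
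\end{equation}
Line bundles are spherical, and so are line bundles on a smooth rational curve with normal bundle $\OO(-1)^2$.

\begin{lem}\label{l5}
There are a Calabi--Yau threefold $Z$ with a reflection $g$, a smooth rational curve $C\subset Z$ with normal bundle $\OO(-1)^2$, and a line bundle $N$ on $Z$ of degree $0$ on $C$ and of degree $-1$ on $g(C)$.
\end{lem}

\textit{Proof:} Let $x,y,u,v$ be affine coordinates on $(\PP^1)^4$, and let $g$ exchange $x$ and $y$. The invariant polynomials of multidegree $(2,2,2,2)$ are the pull-backs of the sections of $\OO(2,2,2)$ on $\PP^2\times\PP^1\times\PP^1$, so they form a linear system without base points. A general member $Z$ is a Calabi--Yau threefold. The fixed locus of $g$ on $Z$ is the divisor $\{x=y\}$, so $g$ is a reflection.

Write the equation of $Z$ as $F_0+F_1x+F_2x^2$, with $F_i$ depending on $(y,u,v)$. For the invariant polynomial $u+xy+v(x^2+y^2)$ we have $(F_0,F_1,F_2)=(u+vy^2,y,v)$, and these functions have a transverse common zero at the origin. We take for $Z$ a smooth member close to this one, so that the $F_i$ still have a transverse common zero $s$. The curve $C=\PP^1\times\{s\}$ lies in $Z$. Its normal bundle is the kernel of $(1,x,x^2) : \OO^3\to\OO(2)$, which is $\OO(-1)^2$. It remains to take $N=\OO(0,-1,0,0)$. \hfill $\Box$ \\

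\begin{prop}\label{p5}
With the notation of Lemma \ref{l5}, let $a=[\OO_C(-1)]\in K(Z)$. There is a point object in $D^b(Z)$ whose class is $g_*a-a$.
\end{prop}

\textit{Proof:} Put $a'=g_*a$ and $\nu=[N]$, and let $\pi$ be the class of a point, so that $[\OO_C]=a+\pi$. The Euler form vanishes on the span of $\pi$, $a$ and $a'$, and
$$\chi(\nu,\pi)=1, \qquad \chi(\nu,a)=0, \qquad \chi(\nu,a')=1.$$
Consider the autoequivalence
$$\Phi=T_N^{-1}\circ T_{\OO_{g(C)}(-1)}^{-1}\circ T_{\OO_C}\circ T_N.$$
By (\ref{e2}), its four factors transform $\pi$ successively as follows:
$$\pi\ \longmapsto\ \pi-\nu\ \longmapsto\ -\nu-a\ \longmapsto\ -\nu-a+a'\ \longmapsto\ a'-a.$$
The image under $\Phi$ of any skyscraper sheaf is therefore a point object of the required class. \hfill $\Box$ \\

\begin{thm}\label{t3}
For every $n\geq4$ there are a Calabi--Yau $n$-fold $X$ and a point object $P\in D^b(X)$ whose class in $K(X)$ is zero. In particular, its class in topological K-theory and its Chern character vanish.
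\end{thm}

\textit{Proof:} Let $X$ be the Kummer manifold of any pair $(Z,g)$, let $e\in E^\circ$, and let $F\in D^b(Z)$. We make two observations.

First, the restriction of $j$ to $Z\times(E^\circ\setminus\{-e\})$ is \'etale, and it is an isomorphism over $j_e(Z)$. Pull-back along it is thus fully faithful on complexes supported on $j_e(Z)$. By the K\"unneth formula we obtain a quasi-isomorphism of dg-algebras
$$\RHom_X(j_{e*}F,j_{e*}F)\simeq\RHom_Z(F,F)\otimes\RHom_E(\OO_e,\OO_e).$$
The last factor is an exterior algebra on one generator of degree one. Hence $j_{e*}$ sends point objects to point objects.

Second, as $e$ varies, the objects $j_{e*}F$ form an algebraic family over the connected curve $E^\circ$. Their class in $K(X)$ is therefore independent of $e$, and (\ref{e1}) gives
$$j_{e*}\circ g_*=(j_{-e})_*=j_{e*} : K(Z)\longrightarrow K(X).$$

We now take $(Z,g)$ as in Lemma \ref{l5}, and for $F$ the object of Proposition \ref{p5}. Then $P=j_{e*}F$ is a point object on the Calabi--Yau fourfold $X$, and its class is $j_{e*}(g_*a-a)=0$. For $n>4$ we iterate the Kummer construction, and push $P$ forward by $j_{e*}$ at each step. \hfill $\Box$ \\

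\begin{cor}\label{c1}
Let $P$ be the object of Theorem \ref{t3}. No equivalence $D^b(X)\simeq D^b(X',\alpha)$, with $X'$ smooth projective and $\alpha$ a Brauer class, sends $P$ to a shift of a skyscraper sheaf. Moreover $P$ is not semistable for any numerical Bridgeland stability condition.
\end{cor}

\textit{Proof:} We have $\chi(G,P)=0$ for every $G\in D^b(X)$, whereas a skyscraper sheaf pairs non-trivially with any non-zero twisted vector bundle. This proves the first assertion. The second holds because a non-zero semistable object has a non-zero central charge. \hfill $\Box$

\end{document}
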